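\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}{Definition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{The signature operator of a metric manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a signature operator on every compact oriented topological
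manifold, or homology manifold, that carries a doubling and linearly locally
contractible metric. The construction uses Alexander--Spanier cochains in place
of an atlas, and it is the same in even and odd dimensions. The operator
recovers the metric up to bi-Lipschitz equivalence, its eigenvalue counting
function is comparable to the covering number, and its Chern character is the
Hirzebruch class up to powers of two. Its higher analytic indices express the
rational Pontryagin classes as traces, by one formula for both parities. This
carries the theorems of Teleman and of Connes, Sullivan and Teleman over to
spaces which may contain no rectifiable curve. In top degree we obtain a
Helton--Howe formula for fractal manifolds, in which the multiplicity is
Quinn's resolution index.
\end{abstract}

\maketitle

\section{Introduction}

The problem of finding a signature operator on spaces that satisfy Poincar\'e
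duality locally, but have no smooth structure, goes back to Singer's program
for index theory \cite{Si}. It was solved for polyhedra by Cheeger \cite{Ch},
for Lipschitz manifolds by Teleman \cite{T1}, and for even-dimensional
quasiconformal manifolds by Connes, Sullivan and Teleman \cite{CST}; Hilsum
\cite{Hi} later allowed certain Sobolev atlases. Combined with the higher
indices of Connes and Moscovici \cite{CM}, such operators give local
expressions for the topological Pontryagin classes \cite{CST,MW}. Gorokhovsky
and Moscovici \cite{GM} then showed, for pseudodifferential operators, that the
higher indices of both parities are traces of the kind first computed by Helton
and Howe \cite{HH}.

All these operators act on differential forms, and so depend on coordinates.
Many manifolds come instead with a metric that no Lipschitz atlas can describe.
Examples are snowflake spheres, sub-Riemannian manifolds, and spherical
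boundaries of hyperbolic groups. The usual setting for analysis on such spaces
is the class of doubling, linearly locally contractible metrics (see
\cite{Se,BMW}), which is stable under quasisymmetric maps. There are spectral
triples and Fredholm modules on particular fractals, on Carnot manifolds and on
boundaries of groups \cite{CIS,Ha,EN}, but they do not provide a signature
operator in this setting.

We construct one here, for every compact oriented homology $n$-manifold $X$
with such a metric. The only data are nets in $X$ at all dyadic scales and a
cycle representing the orientation. If $F$ is the phase of the operator and
$\phi=\sum_i f_0^i\otimes\dots\otimes f_m^i$ is a totally antisymmetric
Lipschitz Alexander--Spanier cocycle of degree $m=n-4j\ge1$, our main result
(Theorem~\ref{main}) is the formula
\[
\Tr\Big(\sum_i\gamma F[F,f_0^i]\cdots[F,f_m^i]\Big)
=\frac{2\,\epsilon_{n,m}}{\pi^{m/2}\,\Gamma(\frac m2+1)}\,
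\big\langle L_j(X)\cup[\phi],[X]\big\rangle .
\]
Here $\gamma$ is the grading, taken to be $1$ for odd $n$, and $\epsilon_{n,m}$
is a universal fourth root of unity. For $j>0$ these traces determine the
rational Pontryagin classes of degree less than $n$. For $j=0$ they compute
$L_0(X)$, which is $1$ for a topological manifold and is Quinn's index
\cite{Qu} in general. If the Minkowski dimension of $X$ is less than $n+1$, the
cocycle condition can be dropped in top degree, and the formula becomes one of
Helton--Howe type (Corollary~\ref{HHcor}).

The operator is built in \S\ref{operator} on a hyperbolic filling of $X$, in
the sense of Bourdon and Pajot \cite{BP}. It is a weighted version of the
operator that Higson and Roe \cite{HR1}, following Mishchenko, attach to a
Poincar\'e complex. The main point is that the filling satisfies Poincar\'e
duality with bounds independent of scale and location, although the
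contractions of balls are merely continuous. The Chern character is computed in
\S\ref{formulas} on an open cone, as in the work of Pedersen, Roe and
Weinberger \cite{PRW}. There we compare $L$-theory with and without norm
bounds, which removes the metric from the problem.

The conditions on the metric are used throughout, and we make no claim for
arbitrary metrics. We also take the topological $L$-class from controlled
surgery, so the paper does not give a new proof of Novikov's theorem.

\section{The signature operator}\label{operator}

\subsection{Cochains at all scales}

\begin{defn}
A \emph{metric manifold} of dimension $n\ge1$ is a compact connected metric
space $(X,d)$ such that:
\begin{itemize}
\item[(a)] every ball is covered by a bounded number of balls of half the
radius;
\item[(b)] for some $\Lambda$ and all small $r$, every ball $B(x,r)$ is
null-homotopic in $B(x,\Lambda r)$;
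\item[(c)] $X$ is an oriented integral homology $n$-manifold.
\end{itemize}
\end{defn}

By (a) and (b), $X$ is a finite-dimensional ANR. Let $\cN(r)$ be the least
number of $r$-balls covering $X$, and let
$Q=\limsup_{r\to0}\log\cN(r)/\log(1/r)$ be the upper Minkowski dimension. It
is finite by (a). We put $N=n+1$ and rescale so that $X$ has diameter less than
$1$. The letter $C$ denotes constants independent of scale and location.

For $k\ge0$ choose a maximal $2^{-k}$-separated set $V_k\subset X$. The set
$V_0$ is a single point, the \emph{root}. An element $v$ of the disjoint union
$V=\bigsqcup V_k$ has a position $x_v\in X$, a level $k_v$ and a radius
$r_v=2^{-k_v}$. Two distinct elements $v,w$ are \emph{adjacent} if
\[
|k_v-k_w|\le1\quad\text{and}\quad d(x_v,x_w)\le3r_v+3r_w .
\]
Let $Z$ be the simplicial complex whose simplices are the sets of pairwise
adjacent vertices. Thus a cochain on $Z$ restricts, on each level, to an
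Alexander--Spanier cochain at the corresponding scale. Let $Z(v,\rho)$ be the
full subcomplex on the ball of radius $\rho$ about $v$ in the edge metric. By
(a), $Z$ has bounded valence. Hence it is finite-dimensional, and for each
$\rho$ the pointed complexes $Z(v,\rho)$ fall into finitely many isomorphism
types.

\begin{lemma}\label{contr}
For every $\rho$ there is $\rho'$ such that each $Z(v,\rho)$ is null-homotopic
in $Z(v,\rho')$.
\end{lemma}

\begin{proof}
Give each $u\in V_k$, $k\ge1$, a parent $u'\in V_{k-1}$ with
$d(x_u,x_{u'})\le2r_u$. In a finite subcomplex whose largest level is $k$,
replace every vertex of level $k$ by its parent. If $u,w$ lie in a common
simplex and $k_u=k$, then
\[
d(x_{u'},x_w)\le5r_u+3r_w\le3r_{u'}+3r_w .
\]
If also $k_w=k$, then $d(x_{u'},x_{w'})\le10r_u\le6r_{u'}$. So the replacement
is a simplicial map into $Z$, contiguous to the inclusion.

Start from $Z(v,\rho)$, whose positions lie within $C_\rho r_v$ of each other,
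and repeat until all vertices have level $l=\max(0,k_v-j)$, where $j\ge\rho$.
Each position moves by at most $2\cdot2^{-l}$. If $2^j\ge C_\rho$, the final
image lies in one simplex.
\end{proof}

The same ascent shows that $v$ and $w$ are at bounded distance in $Z$ exactly
when $|k_v-k_w|$ and $d(x_v,x_w)/r_v$ are bounded.

\subsection{Poincar\'e duality with bounds}

Let $Y$ be the open cone obtained from $X\times[-1,\infty)$ by collapsing
$X\times\{-1\}$. Away from its vertex, $Y$ is an oriented homology
$N$-manifold. Cover $Y$ by the sets $B(x_v,2r_v)\times(k_v-1,k_v+1)$, adding
the vertex to the set indexed by the root. A subordinate partition of unity
defines a proper map $\alpha\colon Y\to Z$. The \emph{size} of a subset of $Y$
is the diameter of its image.

A set of bounded size lies in a box $B(x,C2^{-t})\times(t-C,t+C)$. It is
therefore null-homotopic in a set of bounded size. For large $t$ this follows
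from (b), and for the remaining $t$ we contract to the vertex. Induction over
skeleta now extends $v\mapsto(x_v,k_v)$ to a map $\beta\colon Z\to Y$ sending
simplices to sets of bounded size. The same induction gives homotopies
$\alpha\beta\simeq\mathrm{id}$ and $\beta\alpha\simeq\mathrm{id}$ with tracks
of bounded size. The first uses Lemma~\ref{contr}. For the second we also use
that the identity of the ANR $Y$ factors, up to an arbitrarily small homotopy,
through a finely triangulated finite-dimensional complex. In particular
\[
H^j_c(Z;\Z)\cong H^j_c(Y;\Z)\cong\widetilde H^{j-1}(X;\Z).
\]
This group vanishes for $j>N$, and the orientation gives an isomorphism
$\int\colon H^N_c(Z;\Z)\to\Z$.

Let $C^j$ be the space of finitely supported real alternating $j$-cochains on
$Z$. We give it the orthonormal basis $e_\sigma$ indexed by the simplices, and
use this basis to identify chains with cochains. The boundary operator is then
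$\delta^*$. An operator is \emph{controlled} if its matrix entries are bounded
and vanish for simplices beyond some fixed distance. Such an operator is
bounded on $\ell^2$. An operator is \emph{finite} if it has finitely many
nonzero entries.

\begin{lemma}\label{local}
For every sufficiently large $\rho$ there are $\rho'$ and $C$ such that the
following hold for all but finitely many $v$.
\begin{itemize}
\item[(i)] Let $a\in C^j$ be a cocycle supported in $Z(v,\rho)$, with
$\int a=0$ if $j=N$. Then $a=\delta b$, with $b$ supported in $Z(v,\rho')$ and
$\|b\|\le C\|a\|$.
\item[(ii)] There is an integral $N$-cocycle $u_v$ supported in $Z(v,\rho)$,
with $\int u_v=1$ and $\|u_v\|\le C$.
\item[(iii)] Every $N$-cocycle $a$ supported in $Z(v,\rho)$ satisfies
$|\int a|\le C\|a\|$.
\item[(iv)] Let $c$ be a cycle supported in $Z(v,\rho)$, of augmentation zero
if its degree is $0$. Then $c=\delta^*c'$, with $c'$ supported in $Z(v,\rho')$
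and $\|c'\|\le C\|c\|$.
\end{itemize}
\end{lemma}

\begin{proof}
We first ignore the norms. In (i), $\alpha^*a$ defines a class in $H^j_c(U)$
for an open set $U$ of bounded size. Choose an open set $U'$ of bounded size in
which $U$ is null-homotopic. For all but finitely many $v$ it misses the vertex
of $Y$. Poincar\'e duality \cite[Ch.~V]{Br} identifies $H^j_c(U)\to H^j_c(U')$
with $H_{N-j}(U)\to H_{N-j}(U')$, so $\alpha^*a$ dies in $U'$. Pulling back by
$\beta$ and using $\alpha\beta\simeq\mathrm{id}$ gives $b$. For (ii), pull back
by $\beta$ the compactly supported class dual to the point $(x_v,k_v)$.
Statement (iv) follows from Lemma~\ref{contr}.

The equations in (i) and (iv) are linear systems that depend only on the
isomorphism type of $Z(v,\rho'+1)$. There are finitely many types, which gives
the two norm bounds. Now restrict $\int$ to the integral $N$-cocycles supported
in $Z(v,\rho)$. It maps onto $\Z$. By (i), its kernel consists of the
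coboundaries of real cochains supported in $Z(v,\rho')$. So this functional is
also determined, up to sign, by the isomorphism type. This proves (iii) and the
bound in (ii).
\end{proof}

\begin{lemma}\label{cycle}
There is a locally finite $N$-cycle $z$ on $Z$, with bounded coefficients, such
that $\langle a,z\rangle=\int a$ for every cocycle $a\in C^N$.
\end{lemma}

\begin{proof}
We construct controlled maps $h\colon C^j\to C^{j-1}$, $j>N$, with
$\delta h+h\delta=1$, by descending induction on $j$. The cochain
$e_\sigma-h\delta e_\sigma$ is a cocycle of bounded norm supported near
$\sigma$. Let $he_\sigma$ be the primitive given by Lemma~\ref{local}(i). For
the finitely many exceptional $\sigma$ take any finitely supported primitive,
which exists because $H^j_c(Z)=0$. For an $N$-simplex $\sigma$ put
\[
z(\sigma)=\int(e_\sigma-h\delta e_\sigma).
\]
These numbers are bounded by Lemma~\ref{local}(iii). On cocycles $z$ agrees
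with $\int$. In particular it vanishes on coboundaries, so it is a cycle.
\end{proof}

Fix any such $z$. Let $a\wedge b$ be the total antisymmetrization of the cup
product. It is graded commutative and satisfies the Leibniz rule. Define
$T\colon C^j\to C^{N-j}$ by $(Ta,b)=\langle a\wedge b,z\rangle$. Then $T$ is
controlled, and on $C^j$ we have $T^*=(-1)^{j(N-j)}T$ and
$T\delta=(-1)^{j+1}\delta^*T$. After complexifying, set
\begin{equation}\label{SB}
S=i^{\,j(j-1)+\lfloor N/2\rfloor}\,T\ \text{ on }C^j,\qquad
B=\delta+\delta^* .
\end{equation}
The two identities become $S=S^*$ and $S\delta+\delta^*S=0$.

\begin{prop}\label{duality}
Modulo finite operators, the mapping cone of $T$ has a controlled contraction.
Consequently $S+B$ and $S-B$ are Fredholm on $\ell^2$.
\end{prop}

\begin{proof}
Up to scalar factors, the differential of the cone is
\[
\Delta(a,c)=(\delta a,\ Sa+\delta^*c),\qquad a\in C^j,\ c\in C^{N-j+1}.
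\]
Let $(a,c)$ be a $\Delta$-cycle supported in a ball of bounded radius about a
non-exceptional vertex $v$. If $j=N$, then $\int a$ is the augmentation of the
boundary $Ta$, so it vanishes. In every degree we may therefore write
$a=\delta b$ and subtract $\Delta(b,0)$, which reduces us to $a=0$. Then $c$ is
a cycle. If its degree is $0$, subtracting a multiple of
$\Delta(u_v,0)=(0,Su_v)$ makes its augmentation zero. Finally $c=\delta^*c'$,
that is, $(0,c)=\Delta(0,c')$. By Lemma~\ref{local}, each step enlarges
supports and norms by a bounded amount.

The descending induction of Lemma~\ref{cycle} now gives a controlled $h$ with
$(\Delta h+h\Delta)e=e$ for all but finitely many basis vectors $e$. So
$\Delta$ is exact in a faithful representation of the Calkin algebra, and
\[
\Delta+\Delta^*=\begin{bmatrix}B&S\\S&B\end{bmatrix}\cong(B+S)\oplus(B-S)
\]
is invertible there.
\end{proof}

\subsection{The operator and its spectrum}

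Choose a vertex of each simplex $\sigma$, and write
$x_\sigma,k_\sigma,r_\sigma$ for its position, level and radius. Let $\cH$ be
the sum of two copies of the complex $\ell^2$-cochains. Define an action of
$C(X)$ and a weight $w$ on $\cH$ by
\[
fe_\sigma=f(x_\sigma)e_\sigma,\qquad we_\sigma=r_\sigma^{-1}e_\sigma ,
\]
and put
\begin{equation}\label{H0}
H_0=(S+B)\oplus(S-B).
\end{equation}
If $n$ is even, $H_0$ is odd for the grading $\gamma$ that equals $(-1)^j$ on
the first copy of $C^j$ and $-(-1)^j$ on the second. If $n$ is odd we set
$\gamma=1$.

We now make $H_0$ invertible. For even $n$, first adjoin finitely many basis
vectors at the root, so as to cancel the index. This changes the $K$-homology
class only by a multiple of the class of a point. Then add a finite selfadjoint
operator, odd if $n$ is even, to obtain an invertible operator $H$. Since
invertibility is an open condition, we may assume that no nonzero entry of
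$H_0$ is cancelled.

\begin{defn}
The \emph{signature operator} of $X$ is
\[
D=w^{1/2}Hw^{1/2},
\]
understood as the inverse of the injective compact selfadjoint operator
$G=w^{-1/2}H^{-1}w^{-1/2}$. Its phase is $F=D|D|^{-1}$.
\end{defn}

We write $\|\cdot\|_p$ for the norm of the Schatten ideal $\cL^p$.

\begin{thm}\label{analysis}
The signature operator of a metric manifold has the following properties.
\begin{itemize}
\item[(i)] A function $f\in C(X)$ has bounded commutator with $D$ if and only
if it is Lipschitz, and $C^{-1}\Lip f\le\|[D,f]\|\le C\Lip f$.
\item[(ii)] For large $\lambda$, the number of eigenvalues of $D$ in
$[-\lambda,\lambda]$ lies between $C^{-1}\cN(1/\lambda)$ and
$C\cN(1/\lambda)$.
\item[(iii)] $\|[F,f]\|_p\le C_p\Lip f$ for every $p>Q$.
\item[(iv)] If $a,b\in C(X)$ have disjoint supports, then $aFb\in\cL^1$.
\item[(v)] $F$ and $\sgn H$ define the same class $[D]\in K_n(X)$.
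\end{itemize}
\end{thm}

\begin{proof}
(i) Let $K_f$ be the matrix with entries
$(r_\sigma r_\tau)^{-1/2}H_{\sigma\tau}\,(f(x_\tau)-f(x_\sigma))$. If $f$ is
Lipschitz, then $K_f$ is controlled and $\|K_f\|\le C\Lip f$. The identity
$[f,G]=GK_fG$ shows that $f$ preserves the domain of $D$ and that $[D,f]=K_f$.

Conversely, the entries between vertices and edges give
$|f(x_u)-f(x_v)|\le Cr_u\|[D,f]\|$ for adjacent $u,v$. Suppose
$2^{-k-1}<d(x,y)\le2^{-k}$. For $l\ge k$ choose $u_l,v_l\in V_l$ within
$2^{-l}$ of $x$ and $y$ respectively. Summing along the path
$\dots,u_{k+1},u_k,v_k,v_{k+1},\dots$ gives the lower bound.

(ii) Let $d_k$ be the number of basis vectors of level at most $k$. Since $X$
is connected, $|V_{k+l}|\ge C^{-1}2^l|V_k|$. So $d_k$ is comparable to $|V_k|$,
and hence to $\cN(2^{-k})$. On the span of these vectors
$\|D\xi\|\le C2^k\|\xi\|$. On the other hand, $G$ is the sum of an operator of
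rank at most $2d_k$ and an operator of norm at most $C2^{-k}$. The claim
follows from the min-max principle and doubling. In particular
$D^{-1}\in\cL^p$ for $p>Q$.

(iii) Put $R=R(\lambda)=(D-i\lambda)^{-1}$. Then
$F=\frac1\pi\int_\R R\,d\lambda$ as a strong principal value, and
\[
[F,f]=-\frac1\pi\int_\R RK_fR\,d\lambda .
\]
For $Q<p'<p$, (ii) gives $\|R\|_{2p}^2\le C(1+|\lambda|)^{-2+p'/p}$, which is
integrable.

(iv) Fix $p>Q$ and an integer $M>p+1$. Choose Lipschitz functions
$\chi_1,\dots,\chi_M$ vanishing on $\supp b$, with $\chi_1=1$ near $\supp a$
and $\chi_{l+1}=1$ near $\supp\chi_l$. Then $\chi_lRb=RK_{\chi_l}Rb$, and each
operator $K_{\chi_l}(1-\chi_{l+1})$ is finite. Iterating, we get
\[
aRb=aRK_{\chi_1}R\cdots K_{\chi_M}Rb+\cdots,
\]
where each of the $M-1$ omitted terms contains a fixed finite operator and at
least two factors $R$. Hence $\|aRb\|_1\le C(1+|\lambda|)^{-2}$, and we
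integrate.

(v) For $0\le s\le1$ let $G_s=w^{-s/2}H^{-1}w^{-s/2}$ and $F_s=\sgn G_s$. The
$G_s$ are injective and strongly continuous in $s$, so the $F_s$ are strongly
continuous. For Lipschitz $f$,
\[
[F_s,f]=-\frac1\pi\int_\R A_s(\lambda)K_fA_s(-\lambda)^*\,d\lambda,
\]
where $A_s(\lambda)=(1-i\lambda G_s)^{-1}w^{-s/2}H^{-1}w^{-1/2}$. Since
$w^{-1/2}$ is compact, $A_s(\lambda)$ is compact and norm continuous in $s$.
Its norm is at most $C(1+|\lambda|)^{-1}$. So $[F_s,f]$ is compact and norm
continuous, and $(F_s)$ is a homotopy of Kasparov modules from $\sgn H$ to $F$.
\end{proof}

\subsection{Higher analytic indices}

As in \cite{GM}, we use Alexander--Spanier cochains that are totally
antisymmetric finite sums
\[
\phi=\sum_if_0^i\otimes\dots\otimes f_m^i ,
\]
now with Lipschitz factors. A tensor is \emph{locally zero} if it vanishes near
the diagonal, and $\phi$ is a \emph{cocycle} if $\delta\phi$ is locally zero.
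Germs of such cochains form a fine resolution of the constant sheaf, so they
compute $H^\bullet(X;\C)$. On a smooth manifold the class $[\phi]$ of a smooth
cocycle is that of the form $\lambda(\phi)=\sum_if_0^i\,df_1^i\cdots df_m^i$.
We put
\[
\Theta(\phi)=\sum_i\gamma F[F,f_0^i]\cdots[F,f_m^i].
\]
The individual terms need not be of trace class.

Let $a_0=2$, $a_1=4$ and $a_{j+2}=2(j+1)a_j$, so that
\begin{equation}\label{aj}
a_{2q}=\frac{2\,(2q)!}{q!},\qquad a_{2q-1}=4^q(q-1)! .
\end{equation}
The next statement is the counterpart of the trace formulas of
\cite[\S3]{GM}. Properties (iii) and (iv) of Theorem~\ref{analysis} take the
place of the symbol calculus.

\begin{prop}\label{pairing}
Let $\phi$ be a cocycle of degree $m\ge1$, with $m\equiv n\pmod2$. Then
$\Theta(\phi)\in\cL^1$ and
\[
\Tr\Theta(\phi)=\pm\frac{a_m}{(2\pi i)^{\lceil m/2\rceil}\,m!}\,
\big\langle[\phi],\ch_m[D]\big\rangle ,
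\]
with a sign that depends only on $m$.
\end{prop}

\begin{proof}
Multiply each factor of a locally zero tensor by a sufficiently fine Lipschitz
partition of unity. This writes the tensor as a finite sum of tensors
$f_0\otimes\dots\otimes f_j$ in which at least two cyclically consecutive pairs
of factors have disjoint supports. Indeed, with at most one such pair the
supports form a chain of small diameter, and the corresponding part of the
tensor vanishes. Consider a word that contains these $f_0,\dots,f_j$ in their
cyclic order, interspersed with $F$ and $\gamma$. It is of trace class by
Theorem~\ref{analysis}(iv). By Lidskii's theorem its trace is invariant under
cyclic permutations.

The following functionals are therefore defined on locally zero Hochschild
chains:
\begin{align*}
\tau_j(f_0,\dots,f_j)&=\Tr\big(\gamma F[F,f_0][F,f_1]\cdots[F,f_j]\big),
&j&\equiv n\pmod 2,\\
\eta_j(f_0,\dots,f_j)&=\Tr\big(\gamma Ff_0[F,f_1]\cdots[F,f_j]\big),
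&j&\not\equiv n\pmod 2 .
\end{align*}
In this proof $b$ and $B$ denote the operators of the normalized cyclic
complex. Since $F$ anticommutes with each $[F,f]$, the functional $\tau_j$ is
cyclic and equals $2\Tr(\gamma f_0[F,f_1]\cdots[F,f_j])$. As in \cite{Co}, it
follows that
\begin{equation}\label{trans}
\eta_{j+1}(Bc)=(j+1)\,\tau_j(c),\qquad\eta_{j-1}(bc)=-\tfrac12\,\tau_j(c)
\end{equation}
for every locally zero $j$-chain $c$.

Regard $\phi$ as a Hochschild chain. By antisymmetry $b\phi=0$, and
$B\phi=(m+1)\,1\otimes\phi=(m+1)\,\delta\phi$ in the normalized complex. The
operator under the trace in $\eta_{m+1}(\delta\phi)$ is exactly $\Theta(\phi)$.
Thus $\Theta(\phi)\in\cL^1$, and
\begin{equation}\label{first}
\eta_{m+1}(B\phi)=(m+1)\Tr\Theta(\phi).
\end{equation}
If $\phi$ is a coboundary, each of its terms has a factor $1$, so
$\Theta(\phi)=0$. If $\phi$ is locally zero, then
$\Tr\Theta(\phi)=-2\eta_{m-1}(b\phi)=0$. So the trace depends only on $[\phi]$.

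Since $X$ is a compact Euclidean neighborhood retract, there is a Lipschitz map
$g$ from $X$ to a closed smooth manifold $W$ which is surjective on cohomology.
We may thus assume that $\phi$ is a smooth cocycle on $W$, and let
$C^\infty(W)$ act through $g$. The locally zero chains form a $b$-acyclic
subcomplex \cite{T2}. To see this for finite sums of tensors, let
$\theta=\sum\chi_\nu\otimes\chi_\nu$, where $\sum\chi_\nu^2=1$. Multiplication
by $\theta(x_0,x_1)\cdots\theta(x_j,x_0)$ is chain homotopic to the identity,
by the standard homotopy of the bar resolution, which preserves locally zero
chains. It kills a given locally zero chain when the supports of the $\chi_\nu$
are small.

We can therefore complete $c_m=\phi$ to a periodic cycle
$c=(c_m,c_{m+2},\dots)$ whose higher components are locally zero. By
\eqref{trans} and \eqref{first},
\[
\Tr\Theta(\phi)/a_m=\tau_M(c_M)/a_M\qquad\text{for }M=m+2,\ m+4,\dots
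\]
For large $M$ the cocycle $\tau_M/a_M$ is defined on all chains. It is Connes'
character of the Fredholm module, normalized so that its value on the Chern
character of a projection or a unitary is the index, up to sign \cite{Co}. By
Connes' computation of the periodic cyclic homology of $C^\infty(W)$, the maps
$(2\pi i)^{-\lceil j/2\rceil}\lambda/j!$ identify that homology with de Rham
cohomology. Up to universal signs, they carry the cyclic Chern character to the
topological one, whose values span $H^\bullet(W;\C)$. The image of $c$ is
$(2\pi i)^{-\lceil m/2\rceil}[\phi]/m!$, because $\lambda$ kills locally zero
chains. The formula follows.
\end{proof}

\section{Cohomological formulas}\label{formulas}

It remains to compute $\ch[D]$. Two metrics on the same manifold can have
fillings that are not quasi-isometric. Their cochain complexes are equivalent,
but the equivalence need not be bounded on $\ell^2$. We show that this does not
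affect the signature class.

Let $K$ be a finite complex of geodesic simplices in the unit sphere of a
Euclidean space, and let $OK=\{ty: t\ge0,\ y\in K\}$, with $O\emptyset=\{0\}$.
Let $\cA(K)$ be the following category. An object is a family of
finite-dimensional real inner product spaces indexed by $OK$, with finitely
many nonzero members in each bounded set. A morphism is a matrix whose entries
vanish beyond some fixed distance. The involution is the transpose. Let
$\cB(K)$ be the subcategory with the same objects, in which morphisms are also
required to be bounded on the Hilbert direct sums. Let $\cA_\infty(K)$ and
$\cB_\infty(K)$ be the quotients by the finite matrices. All $L$-groups below
are symmetric and are tensored with $\Q$, so decorations play no role.

We use two results from controlled topology.
\begin{itemize}
\item[(I)] A Karoubi filtration of an additive category with involution gives a
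long exact sequence of $L$-groups, and a category with an Eilenberg swindle
compatible with the involution has vanishing $L$-groups \cite{CP}.
\item[(II)] There is an isomorphism, natural in $K$,
\[
L_N(\cA_\infty(K))\cong\bigoplus_{j\in\Z}H_{n-4j}(K;\Q).
\]
Let $X$ be a compact oriented ANR homology $n$-manifold and $g\colon X\to K$ a
map. The isomorphism takes the bounded symmetric signature of
$X\times(0,\infty)\to OK$, $(x,t)\mapsto tg(x)$, to $g_*(L(X)\cap[X])$. See
\cite[\S\S16, 25 and Appendix~C]{Ra} and \cite{FP}, and compare \cite{RW}.
\end{itemize}
For a topological manifold, $L(X)=\sum L_j(X)$ is the Hirzebruch class. For a
homology manifold, (II) is its definition, and $L_0(X)\in1+8\Z$ is Quinn's
index.

\begin{lemma}\label{compare}
The map $L_\bullet(\cB_\infty(K))\to L_\bullet(\cA_\infty(K))$ is an
isomorphism.
\end{lemma}

\begin{proof}
Both $\cA(K)$ and $\cB(K)$ are Karoubi filtered by the same category of
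finite-dimensional spaces. By (I), it suffices to treat $\cB(K)\to\cA(K)$. We
use induction on the number of simplices. For $K=\emptyset$ the categories
coincide.

If $K$ is a simplex $\sigma$, translation by a nonzero vector of $O\sigma$
maps $O\sigma$ into itself. The sum of all iterated translates of an object is
again an object. A sum of copies of a bounded operator is bounded, and so is
the shift between copies. Hence both categories have an Eilenberg swindle.

In general write $K=K'\cup\sigma$, with $\sigma$ maximal and
$K'\cap\sigma=\partial\sigma$. The objects supported at bounded distance from
$OK'$ give a Karoubi filtration of $\cB(K)$, by a subcategory equivalent to
$\cB(K')$. The quotient is equivalent to the analogous quotient of
$\cB(\sigma)$ by $\cB(\partial\sigma)$, since a point of $O\sigma$ near $OK'$
is near $O\partial\sigma$. These identifications use only coordinate
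projections and bounded displacements, so they hold in the same way for $\cA$.
The five lemma completes the induction.
\end{proof}

Since $2$ is invertible, a class in $L_N(\cB_\infty(K))$ is represented by a
finite complex $(E,\delta)$ with a strictly graded symmetric duality $T$.
Define $S$, $B$, $H_0$ and $\gamma$ as in \eqref{SB} and \eqref{H0}. As in
Proposition~\ref{duality}, $H_0$ is Fredholm. Let $C(K)$ act by radial
projection. It commutes with all morphisms of $\cB(K)$ modulo compact operators
\cite[Ch.~6]{HR}. So $H_0$ defines a class $\Sign(E,S)\in K_n(K)\otimes\Q$.

\begin{lemma}\label{hom}
$\Sign$ is a homomorphism $L_N(\cB_\infty(K))\to K_n(K)\otimes\Q$, natural for
piecewise linear maps.
\end{lemma}

\begin{proof}
We follow \cite{HR1}. The class is additive, and is unchanged by norm
continuous deformations of $(\delta,S)$ through Poincar\'e complexes. By
\eqref{H0}, it changes sign when $S$ does. Suppose that $E$ is a sum of two
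subcomplexes which $S$ interchanges. Multiplying the two blocks of $S$ by
$e^{\pm it}$ deforms $S$ to $-S$, so in this case the class vanishes.

Let $A\colon(E',S')\to(E,S)$ be a homotopy equivalence. By linear interpolation
we may assume that $S'=A^*SA$. The dualities
\[
\begin{bmatrix}\cos t\;A^*SA&\sin t\;A^*S\\ \sin t\;SA&-\cos t\;S\end{bmatrix},
\qquad0\le t\le\frac\pi2,
\]
join $S'\oplus(-S)$ to a duality that interchanges $E'$ and $E$. So $\Sign$ is
a homotopy invariant.

A null-cobordant complex is homotopy equivalent to the algebraic boundary of a
symmetric complex \cite[\S1]{Ra}, which we may take to be strictly symmetric.
This boundary is the mapping cone of the symmetric form, with a duality that
interchanges its two summands. Scaling the form to zero deforms it to a direct
sum of complexes, so its class vanishes. Finally, a piecewise linear map
extends radially to a Lipschitz map of cones, which gives naturality.
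\end{proof}

\begin{thm}\label{chern}
Let $X$ be a metric manifold of dimension $n$, and let $m\ge1$. Then
\[
\ch_m[D]=\pm\,2^{\lceil m/2\rceil}\,L_j(X)\cap[X]\qquad\text{if }m=n-4j,
\]
with a sign that depends only on $n$ and $m$. If $m\not\equiv n\pmod4$, then
$\ch_m[D]=0$.
\end{thm}

\begin{proof}
By (II) and Lemmas~\ref{compare} and \ref{hom}, $\ch\circ\Sign$ is a linear map
\[
\bigoplus_jH_{n-4j}(K;\Q)\longrightarrow H_\bullet(K;\Q),
\]
natural in the finite complex $K$. Its transpose is an additive rational
cohomology operation. Such operations preserve degree and are scalar in each
degree, because $H^\bullet(K(\Q,m);\Q)$ is free on one generator for $m\ge1$.
So our map multiplies $H_m$ by a number $t_{n,m}$ that does not depend on $K$.

Choose a Lipschitz map $g\colon X\to K$ that is injective on homology, and
place $e_\sigma$ at the point $(k_\sigma+1)g(x_\sigma)\in OK$. The map
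$Y\to OK$, $(x,t)\mapsto(t+1)g(x)$, sends sets of bounded size to sets of
bounded diameter, because $(t+1)2^{-t}$ is bounded. This has two consequences.
First, controlled operators are morphisms of $\cB(K)$. By
Proposition~\ref{duality}, $(C^\bullet,T)$ is then a Poincar\'e complex in
$\cB_\infty(K)$. By Theorem~\ref{analysis}(v), its class $\Sign$ is $g_*[D]$,
up to a multiple of a point. Second, $\alpha\colon Y\to Z$ is a bounded
homotopy equivalence over $OK$, and it takes the fundamental class to $[z]$.
The antisymmetrized cup product is naturally chain homotopic to the usual one.
So in $\cA_\infty(K)$ the same complex represents the symmetric signature in
(II). Since $g_*$ is injective, we obtain the theorem with $t_{n,m}$ in place
of $\pm2^{\lceil m/2\rceil}$.

To find $t_{n,m}$ for $m=n-4j$, $j\ge0$, apply (II) to the projection
$P\times S^m\to S^m$, where $P=(\C P^2)^j$. The resulting homology class is
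$[S^m]$. It is represented in $\cB_\infty(S^m)$ by a periodic triangulation of
$P\times\R^{m+1}$. By \cite[\S5]{HR2}, the analytic signature of this complex
in $K_{m+1}(C^*(\R^{m+1}))\cong\Z$ is the coarse index of the signature
operator of $P\times\R^{m+1}$. Now $P$ has signature $1$, and the signature
operator of $\R^{m+1}$ is a sum of $2^{\lfloor(m+1)/2\rfloor}$ Dirac operators.
So this index is $\pm2^{\lceil m/2\rceil}$ times the generator. The boundary
map $K_{m+1}(C^*(\R^{m+1}))\to\widetilde K_m(S^m)$ is an isomorphism
\cite[Ch.~6]{HR}. It takes the analytic signature, which is the difference
class of $B+S$ and $B-S$, to $\pm\Sign$. Hence
$t_{n,m}=\pm2^{\lceil m/2\rceil}$.
\end{proof}

In particular $\ch_n[D]\ne0$, since $L_0(X)$ is odd. No operator with this
property can have essentially fewer eigenvalues than $D$.

\begin{prop}
Let $D'$ define a spectral triple over the Lipschitz functions on a metric
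manifold $X$, of the parity of $n$. Suppose that $\|[D',f]\|\le\Lip f$ and
$\ch_n[D']\ne0$. Then, for large $\lambda$, $D'$ has at least
$C^{-1}\cN(1/\lambda)$ eigenvalues in $[-\lambda,\lambda]$.
\end{prop}

\begin{proof}
Let $Z_k\subset Z$ be the full subcomplex on $V_k$. A partition of unity gives
a $C2^k$-Lipschitz map $\alpha_k\colon X\to Z_k$. For large $k$, condition (b)
gives $\beta_k\colon Z_k\to X$ with $\beta_k\alpha_k\simeq\mathrm{id}$, where
the images of simplices and the tracks of the homotopy have diameter at most
$C2^{-k}$.

Each ball $B(x_v,2^{-k})$, $v\in V_k$, supports a $K$-theory class that pairs
nontrivially with $D'$. Its pullback by $\beta_k$ is supported in the open star
$O_v$ of the vertices within $C2^{-k}$ of $x_v$. So
$\xi\mapsto\langle\alpha_k^*\xi,[D']\rangle$ is a nonzero homomorphism
$K^n(O_v)\to\Z$. The $O_v$ have finitely many combinatorial types, and their
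$K$-groups are finitely generated. Hence the homomorphism is nonzero on some
member of a fixed finite list of Lipschitz projections or unitaries, constant
off $O_v$.

Choose $C^{-1}|V_k|$ disjoint sets $O_v$ for which the same member works with
the same sign, and glue. We get a $C2^k$-Lipschitz projection $e$ or unitary
$u$ on $X$, of bounded matrix size, whose index is at least $C^{-1}|V_k|-C$ in
absolute value. In the even case, every $\xi=e\xi$ in the kernel of $eD'e$
satisfies $\|D'\xi\|\le C2^k\|\xi\|$. In the odd case, the index is the
spectral flow along the perturbation $u[D',u^*]$, of norm at most $C2^k$. In
both cases the index is bounded by a constant times the number of eigenvalues
of $D'$ in $[-C2^k,C2^k]$.
\end{proof}

We now combine Proposition~\ref{pairing} with Theorem~\ref{chern}. By
\eqref{aj}, the product of the two constants has the same form in both
parities:
\[
c_{n,m}=\pm\frac{2^{\lceil m/2\rceil}a_m}{(2\pi i)^{\lceil m/2\rceil}\,m!}
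=\frac{2\,\epsilon_{n,m}}{\pi^{m/2}\,\Gamma(\frac m2+1)},
\qquad\epsilon_{n,m}^4=1 .
\]
This proves our main result.

\begin{thm}\label{main}
Let $X$ be a metric manifold of dimension $n$, and let $F$ be the phase of its
signature operator. Let $\phi=\sum_if_0^i\otimes\dots\otimes f_m^i$ be a
totally antisymmetric Lipschitz Alexander--Spanier cocycle of degree
$m=n-4j\ge1$. Then the operator below is of trace class, and
\[
\Tr\Big(\sum_i\gamma F[F,f_0^i]\cdots[F,f_m^i]\Big)
=c_{n,m}\,\big\langle L_j(X)\cup[\phi],[X]\big\rangle .
\]
For cocycles of degree $m\ge1$ with $n-m\equiv2\pmod4$, the trace is zero.
\end{thm}

Finally we remove the cocycle condition in top degree. For a continuous map
$f\colon X\to\R^{n+1}$ and $y\notin f(X)$, let $\deg(f,y)$ be the winding
number of $f$ about $y$. In the smooth case
$\int\deg(f,y)\,dy=\int_Xf_0\,df_1\cdots df_n$. The left side keeps a meaning
on fractals, as in Z\"ust's integration of H\"older forms \cite{Zu}.

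\begin{cor}\label{HHcor}
Let $X$ be a metric manifold of dimension $n$ with $Q<n+1$. For every Lipschitz
map $f=(f_0,\dots,f_n)\colon X\to\R^{n+1}$, the function $\deg(f,\cdot)$ is
integrable, and
\begin{multline*}
\frac1{(n+1)!}\sum_{\nu\in S_{n+1}}\sgn(\nu)\,
\Tr\big(\gamma F[F,f_{\nu(0)}]\cdots[F,f_{\nu(n)}]\big)\\
=c_{n,n}\,L_0(X)\int_{\R^{n+1}}\deg(f,y)\,dy .
\end{multline*}
\end{cor}

\begin{proof}
Fix $p$ with $Q<p<n+1$. The $\varepsilon$-neighborhood of $f(X)$ has volume at
most $C\varepsilon^{n+1-p}$, so $f(X)$ is a null set. Extend $v\mapsto f(x_v)$
affinely to $\bar f\colon Z\to\R^{n+1}$. Then $\bar f\alpha$ extends to the
closed cone on $X$, with boundary value $f$. For almost every $y$, the number
$\deg(f,y)$ is thus a signed sum of the coefficients $z(\sigma)$ with
$y\in\bar f(\sigma)$. Since $z$ is bounded,
\[
\int|\deg(f,y)|\,dy\le C\sum_k|V_k|\,2^{-k(n+1)}<\infty .
\]

By Theorem~\ref{analysis}(iii), $\tau_n$ is a cyclic cocycle on all Lipschitz
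functions. Its antisymmetrization on $C^\infty(\R^{n+1})$, acting through $f$,
is a closed $n$-current $\cT$ supported in $f(X)$ \cite{Co}. It satisfies
$\cT(\lambda(\phi))=\Tr\Theta(f^*\phi)$. Write $\cT(\omega)=u(d\omega)$, where
$u$ is a compactly supported distribution. The left side of our formula is
$u(1)$. By Theorem~\ref{main}, $\cT$ is homologous to $c_{n,n}L_0(X)f_*[X]$ in
every neighborhood of $f(X)$. Hence $u=c_{n,n}L_0(X)\deg(f,\cdot)$ off $f(X)$.

It remains to show that $f(X)$ contributes nothing. Let $0\le\chi\le1$ be
smooth, equal to $1$ near $f(X)$ and supported in its
$\varepsilon$-neighborhood, with $|\nabla\chi|\le C/\varepsilon$. Let
$\xi=(\xi_0,\dots,\xi_n)$ be the gradient of the Newtonian potential of $\chi$,
so that $\operatorname{div}\xi=\chi$. The standard potential estimates give
\[
\|\xi\|_\infty\le C\varepsilon^{1-\theta},\qquad
\Lip\xi\le C\log(1/\varepsilon),\qquad\text{where }\theta=\frac p{n+1}<1 .
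\]
It follows that
\[
\|[F,\xi_l\circ f]\|_{n+1}
\le\|[F,\xi_l\circ f]\|_p^{\theta}\,\big(2\|\xi\|_\infty\big)^{1-\theta}
\longrightarrow0\qquad(\varepsilon\to0).
\]
By H\"older's inequality for the trace,
\[
u(\chi)=\sum_l(-1)^l\,\cT\big(\xi_l\,dy_0\cdots\widehat{dy_l}\cdots dy_n\big)
\longrightarrow0 .
\]
On the other hand, $u(1-\chi)$ tends to $c_{n,n}L_0(X)\int\deg(f,y)\,dy$ by
dominated convergence.
\end{proof}

\end{document}
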